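\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cev}[1]{\overleftarrow{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\title{Sharp rates in the local limit theorem for directed polymers, up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the directed polymer in weak disorder, we determine up to constants how fast the point-to-point partition function concentrates when its endpoints are spread out, and how fast it factorizes into two point-to-plane partition functions. The rate depends only on $d$ and on the integrability exponent $p^*$. At the critical temperature it is $(\log n)^{-d/(d+2)}$, and the moment of order $1+\frac2d$ of the partition function has order $\log n$. We also extend the local limit theorem to endpoints at distance $o(n)$ when $p^*>1+\frac2d$, and at distance $n^{1-\theta}$ at the critical temperature.
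\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
In dimension $d\ge3$ and in weak disorder, a long directed polymer feels its environment mainly near its two ends. The local limit theorem makes this precise: the partition function pinned at both ends is close to a product of two point-to-plane partition functions. Sinai \cite{Si} and Vargas \cite{V} proved it under a second moment condition. Junk \cite{J} went beyond that condition, assuming that the integrability exponent $p^*$ exceeds $1+\frac2d$. His main theorem bounds the moments of the pinned partition function and shows that it concentrates, at a polynomial rate, when the endpoints are randomized. Recently Junk and Lacoin \cite{JL4} proved the local limit theorem in the whole weak disorder phase, including the critical point. Their result gives no rate, and it identifies the limit only for endpoints at diffusive distance.

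\smallskip We obtain the optimal form of the concentration bound, with matching upper and lower estimates. It holds at every temperature and in every direction for which weak disorder holds, and in $L^p$ for every $p<p^*$. The main difficulty is the critical point, where the rate is logarithmic.

\subsection{Definition of the model}
Let $d\ge3$ and $\beta>0$. Let $(\omega_{k,z})_{(k,z)\in\Z\times\Z^d}$ be i.i.d.\ and non-constant, with all exponential moments finite, and put $\eta_{k,z}=e^{\beta\omega_{k,z}}/\E e^{\beta\omega_{k,z}}$. For $\lambda\in\R^d$, let $P=P_\lambda$ be the transition matrix of the nearest-neighbor walk that takes the step $e$ with probability proportional to $e^{\lambda\cdot e}$. Let $v=v(\lambda)$ be its mean step. The standard model is $\lambda=0$.

Measures are row vectors, functions are column vectors, and $\1$ is the constant vector. Set
\[
T_{a,b}=\prod_{k=a+1}^b\big(P\operatorname{diag}(\eta_{k,\cdot})\big),\qquad Z_{a,b}=T_{a,b-1}P .
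\]
The forward, backward and pinned partition functions are
\[
W^x_n=T_{0,n}\1(x),\qquad \cev W^{n,y}_\ell=\1Z_{n-\ell-1,n}(y),\qquad W^{x,y}_{0,n}=\frac{Z_{0,n}(x,y)}{P^n(x,y)},
\]
the last one being defined when $P^n(x,y)>0$. It does not depend on $\lambda$. We write $W_n=W_n^0$. Reversing time and reflecting space preserves the model, so $\cev W^{n,y}_\ell$ has the law of $W_\ell$. \emph{Weak disorder} means that the martingale $W_n$ has a positive limit $W_\infty$. Let
\[
q=p^*(\beta,\lambda)=\sup\Big\{p\colon\sup_n\E W_n^p<\infty\Big\},\qquad q_0=1+\frac2d .
\]
We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants. The following is our only input on polymers. Parts (i) and (ii) are proved in \cite{JL2} for general reference walks.

\begin{thmx}[\cite{J,JL1,JL2,JL3}]\label{A}
\begin{enumerate}
\item[(i)] In weak disorder, $q\in[q_0,\infty)$ and $\P(W_\infty>u)\asymp\P(\sup_nW_n>u)\asymp u^{-q}$ for $u\ge1$.
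\item[(ii)] In weak disorder, $\E W_n^q\le Cn$, and $\E W_n^p$ grows exponentially for $p>q$.
\item[(iii)] For $\lambda=0$ there is $\beta_c\in(0,\infty]$ such that weak disorder holds if and only if $\beta\le\beta_c$. If $\beta_c<\infty$, then $p^*(\beta_c,0)=q_0$.
\end{enumerate}
\end{thmx}

\subsection{Statement of the sharp moment bound}
Let $\EE_n(v,M)$ be the set of probability measures $\nu$ on the pairs $(x,y)$ with $P^n(x,y)>0$, $|x|\le M\sqrt n$ and $|y-nv|\le M\sqrt n$. Put $W^\nu_{0,n}=\sum_{x,y}\nu(x,y)W^{x,y}_{0,n}$, and let $r(\nu)$ be the largest atom of the two marginals of $\nu$. For $r\in(0,1]$ and $n\ge1$ define
\[
\Psi(r)=\begin{cases}
r^{\frac12-\frac1d}&\text{if }q>2,\\
r^{\frac12-\frac1d}\sqrt{\log(e/r)}&\text{if }q=2,\\
r^{1-q_0/q}&\text{if }q_0<q<2,\\
(\log(e/r))^{-\frac d{d+2}}&\text{if }q=q_0,
\end{cases}
\qquad\qquad \eps_n=\Psi(n^{-d/2}).
\]

\begin{theorem}\label{main}
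Assume weak disorder at $(\beta,\lambda)$. Let $v=v(\lambda)$, $p\in[1,q)$ and $M\ge1$. Then, for $r\in(0,1]$,
\[
\sup_{n\ge1}\ \sup_{\nu\in\EE_n(v,M),\ r(\nu)\le r}\big\|W^\nu_{0,n}-1\big\|_p\asymp\Psi(r).
\]
For $p\ge q$ the left-hand side is infinite.
\end{theorem}

The case $r=1$ is the uniform moment bound for $W^{x,y}_{0,n}$, which for $\lambda=0$ is due to \cite{J,JL4}. When $q_0<p<q\le2$, \cite[Theorem 1.1]{J} gives the upper bound $Cr^{\chi-\epsilon}$ for every $\epsilon>0$, where $\chi=\min\{\frac{q-1}{q+1},\frac{q-p}q\}(1-\frac{q_0}q)$. This exponent is at most a third of the true one, and it vanishes as $p\uparrow q$.

Theorem~\ref{main} rests on the following result about the point-to-plane partition function.

\begin{theorem}\label{plane}
Assume weak disorder and let $p\in[1,q)$. Then $\|W_\infty-W_n\|_p\asymp\eps_n$. If $q=q_0$, and in particular at $\beta_c$, then moreover
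\[
\E\big[W_n^{1+2/d}\big]\asymp\log n\qquad(n\ge2).
\]
\end{theorem}

In the $L^2$-phase the order $n^{-(d-2)/4}$ is known, with a central limit theorem \cite{CL,CN}. For $q\le2$, the fluctuation exponent of spatial averages of $W_n^x$ was found in \cite{J2,JL2}, up to factors $n^{\pm\epsilon}$. Such an estimate gives no decay when $q=q_0$. For the critical moment, \cite{JL2} proves the bound $Cn$ and conjectures growth $n^{o(1)}$ at $\beta_c$.

\subsection{Consequences for the local limit theorem}

\begin{corollary}\label{llt}
In the setting of Theorem~\ref{main} there is $L$ such that, uniformly in $\ell\ge2$, $n\ge\ell^L$ and $x,y$ with $P^n(x,y)>0$ and $|y-x-nv|\le M\sqrt n$,
\[
\big\|W^{x,y}_{0,n}-W^x_\ell\,\cev W^{n,y}_\ell\big\|_p\asymp\eps_\ell .
\]
\end{corollary}

The next result is uniform over a range of directions, and thus contains the ballistic range of \cite{J}.

\begin{theorem}\label{range}
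Let $\lambda=0$ and $\beta\le\beta_c$, and let $p\in[1,q)$, $M\ge1$ and $\theta\in(0,1)$.
\begin{enumerate}
\item[(i)] If $p>q_0$, there are $\alpha,C>0$ such that $\|W^\nu_{0,n}-1\|_p\le Cr(\nu)^{1-q_0/(p\wedge2)}$ for all $n$, all $|v|\le\alpha$ and all $\nu\in\EE_n(v,M)$.
\item[(ii)] If $q=q_0$, there is $C$ such that $\|W^\nu_{0,n}-1\|_p\le C\Psi(r(\nu))$ for all $n$, all $|v|\le n^{-\theta}$ and all $\nu\in\EE_n(v,M)$.
\item[(iii)] Let $P^n(0,x_n)>0$, with $|x_n|=o(n)$ if $q>q_0$ and $|x_n|\le n^{1-\theta}$ if $q=q_0$. If $\ell_n,m_n\to\infty$ and $\ell_n+m_n<n$, then $\|W^{0,x_n}_{0,n}-W_{\ell_n}\cev W^{n,x_n}_{m_n}\|_p\to0$.
\end{enumerate}
\end{theorem}

Part (iii) was known for $|x_n|\le n^{1-\theta}$ in the $L^2$-phase \cite{HKNN}, for $|x_n|\le n^{3/4-\theta}$ when $q>q_0$ and $p<2$ \cite{J}, and for $|x_n|=O(\sqrt n)$ in general \cite{JL4}. The range $o(n)$ is conjectured in \cite{JL4} for $\beta<\beta_c$. We prove it under the condition $q>q_0$. This condition is equivalent to $\beta<\beta_c$ for finitely supported environments \cite{J}, and the equivalence is announced in general in \cite{JL4}. We do not address that equivalence. We also do not identify limit laws, or the exact range of endpoints at $\beta_c$.

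\subsection{Strategy of the proof}
Everything is reduced to the fluctuation $F_j$ of the average of $W_\infty^x$ over a cube of side $2^j$. The reduction, in Section~\ref{s:transfer}, dominates a polymer started from a point by a sum of polymers started from flat profiles. It needs a moment bound that is uniform in the drift. For this we use the recursion of \cite{JL4}, in which a thin slab of environment is removed, an idea going back to \cite{J}.

For $q>q_0$, we compute $F_j$ in Section~\ref{s:sub} from a square function and Theorem~\ref{A}(i). For $q=q_0$ the same upper bound is of constant order on each dyadic scale, so it diverges. Section~\ref{s:crit} uses a different argument. A comparison between scales forces $\E W_n^q\ge c\log n$, which gives the upper bound on $F_j$. For the lower bound, let $G_j$ measure the chance that the polymer forms a macroscopic peak beyond scale $j$. A peak can grow into one that is visible on many later scales, and this gives an inequality of the type $G_j-G_{j+1}\le CG_j^2$. The scaling was suggested by the Derrida--Retaux recursion \cite{DR}, but no result on that model is used.

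\section{Auxiliary results}

We write $|a|_s$ for the $\ell^s$ norm of a family $a$, and $|\mu|=|\mu|_1$ for a measure. We put $\|X\|_{q,\infty}=\sup_{t>0}t\,\P(|X|>t)^{1/q}$, which is equivalent to a norm since $q>1$. \emph{Layer} $k$ is the family $\eta_{k,\cdot}$, and $\F_k$ is generated by the layers up to $k$. The operator $\E_I$ integrates out the layers in $I$. For a finite measure $\mu$, set
\[
\mu_k=\mu T_{0,k},\qquad\Delta_N(\mu)=|\mu_N|-|\mu|,\qquad w(k,z)=T_{k,\infty}\1(z).
\]
When $\mu$ is not specified, $\mu=\delta_0$. Let $\rho_j$ be uniform on $\{0,\dots,2^j-1\}^d$, let $\mathcal Q_j$ be the set of dyadic cubes of side $2^j$, and put
\[
F_{j,N}=\|\Delta_N(\rho_j)\|_p,\qquad F_j=F_{j,\infty}.
\]
By convexity, $F_{j,N}$ decreases in $j$ and increases in $N$.

We use the following standard consequences of the local limit theorem for the walk and of Hoeffding's inequality, uniformly for bounded $\lambda$ (see \cite[Chapter 2]{LL} and the appendix of \cite{J}). First,
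\begin{equation}\label{H1}
P^k(x,y)\le Ck^{-d/2}e^{-c|y-x-kv|^2/k}.
\end{equation}
In particular, if $4^j\le k$, then $P^k(0,\cdot)\le C\pi*\rho_j$ for some probability measure $\pi$. Second, if $P^n(x,y)>0$ and $|y-x-nv|\le M\sqrt n$, then
\begin{equation}\label{H2}
P^n(x,y)\ge cn^{-d/2},\qquad P^{n-s}(x',y')=P^n(x,y)\big(1+O(s/\sqrt n)\big).
\end{equation}
Here $s\le\sqrt n$, $|x-x'|_1+|y-y'|_1\le s$, and $y'-x'$ has the parity of $n-s$. For large $n$, positivity of $P^n(x,y)$ in this window is just a parity condition.

Let $\xi=\eta-1$. Telescoping gives the \emph{forward} and \emph{backward expansions}
\[
\mu(T_{a,b}-P^{b-a})f=\sum_{a<k\le b,\,z}(\mu T_{a,k-1}P)(z)\,\xi_{k,z}\,(P^{b-k}f)(z)=\sum_{a<k\le b,\,z}(\mu P^{k-a})(z)\,\xi_{k,z}\,(T_{k,b}f)(z).
\]
If the sites are ordered by increasing, respectively decreasing time, each is a martingale transform $\sum_ia_i\xi_i$ with predictable \emph{coefficients} $a_i$.

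Let $\phi(x)=\sqrt{1+x^2}-1\asymp x^2\wedge|x|$. This function is convex, and $\phi(\sqrt\cdot)$ is concave.

\begin{lemma}\label{mart}
Let $1<p<\infty$ and $\gamma=p\wedge2$.
\begin{enumerate}
\item[(i)] If the $\sigma$-fields $\G_i$ are monotone in $i$, or are independent, then
\[
\big\|\,|(\E[f_{i,s}|\G_i])_{i,s}|_2\big\|_p\le C\big\|\,|(f_{i,s})_{i,s}|_2\big\|_p .
\]
\item[(ii)] For a transform as above, $\|\sum_ia_i\xi_i\|_p\asymp\|\,|a|_2\|_p$, and $\|\,|a|_2\|_p\le(\sum_i\|a_i\|_p^\gamma)^{1/\gamma}$. For $p\le2$ the upper bounds also hold for Hilbert-valued $a_i$.
\item[(iii)] $\E\phi(\sum_ia_i\xi_i)\le C\E\phi(|a|_2)\le C\sum_i\E\phi(a_i)$.
\item[(iv)] For deterministic $a\ge0$, we have $\|\sum a_i\xi_i\|_1\asymp\|\sum a_i\xi_i\|_4\asymp|a|_2$. Uniformly in $p\in[1+\frac1d,2]$,
\[
\E\Big(\sum a_i\eta_i\Big)^p-|a|_1^p\asymp|a|_1^{p-2}|a|_2^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
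For monotone $\sigma$-fields, (i) is Stein's inequality \cite[Chapter IV]{St}. For independent ones, apply it to $\bigvee_{i'\le i}\G_{i'}$ and then to $\bigvee_{i'\ge i}\G_{i'}$.

The first upper bounds in (ii) and (iii) are the conditional square function inequalities of \cite[\S\S20--21]{B}. The second ones follow from subadditivity, or from Minkowski's inequality if $p>2$. For the lower bound in (ii), Burkholder's inequality gives $\|\sum a_i\xi_i\|_p\ge c\|\,|(a_i\xi_i)_i|_2\|_p$, and we apply (i) to $|a_i\xi_i|$.

The first claim in (iv) follows from (ii) and H\"older's inequality. The second follows from the first, since $c\phi(x)\le(1+x)^p-1-px\le x^2$ for $x\ge-1$.
\end{proof}

Part (ii) shows that increasing non-negative coefficients increases the $L^p$ norm, up to a constant. We call this \emph{monotonicity}. For example,
\begin{equation}\label{mono}
\mu\le\pi*\rho_j\quad\Longrightarrow\quad\|\Delta_N(\mu)\|_p\le C|\pi|\,F_{j,N}.
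\end{equation}

\section{From point-to-plane to point-to-point partition functions}\label{s:transfer}

In this section we fix $1<p<p'$ and $K\ge1$, put $\gamma=p\wedge2$, and assume only that
\begin{equation}\label{standing}
|\lambda|\le K,\qquad\|W_n\|_{p'}\le K .
\end{equation}
Constants depend on $d$, $p$, $p'$, $K$ and the law of $\eta$, but not on $n$ or $\lambda$.

\begin{proposition}\label{transfer}
\begin{enumerate}
\item[(i)] For $1\le k\le n$, we have $\|\mu_k(z)\|_p\le Ck^{-d/2}e^{-c|z-kv|^2/k}$.
\item[(ii)] For $4^j\le\ell\le n$, we have $\|W_n-W_\ell\|_p\le CF_{j,n}$.
\item[(iii)] Let $\nu$ be supported on pairs with $P^n(x,y)>0$ and $|y-x-nv|\le K\sqrt n$, and let $r(\nu)\le2^{-dJ}$. Then
\[
\|W^\nu_{0,n}-1\|_p\le C\Sigma_J,\qquad\text{where }\Sigma_J=\sum_{j=0}^J2^{-d(1-1/\gamma)(J-j)}F_{j,n}.
\]
\item[(iv)] For such a pair $(x,y)$ and $4^j\le\ell\le\sqrt n/4$, we have $\|W^{x,y}_{0,n}-W^x_\ell\cev W^{n,y}_\ell\|_p\le C(F_{j,n}+\ell/\sqrt n)$.
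\end{enumerate}
\end{proposition}

We first bound the cost of removing a slab of environment.

\begin{lemma}\label{box}
Let $\mu$ be a random finite measure and $f\ge0$ a random function, such that $\mu$, $f$ and the layers $1,\dots,m$ are independent. Put $\Theta_j(\mu)=(\sum_{Q\in\mathcal Q_j}\|\mu(Q)\|_p^\gamma)^{1/\gamma}$. Then
\[
\|\mu(T_{0,m}-P^m)f\|_p\le C\sum_{j\colon4^j\le m}\Theta_j(\mu)\,\sup_x\|\rho_{j+4}(\cdot-x)(T_{0,m}-P^m)f\|_p .
\]
\end{lemma}

\begin{proof}
In the backward expansion, group the sites $(k,z)$ by the $j$ with $4^j\le k<4^{j+1}$ and by the cube $Q\in\mathcal Q_j$ containing $z-\lfloor kv\rfloor$. Let $\rho^Q$ be a translate of $\rho_{j+4}$ whose support contains the $7\cdot2^j$-neighborhood of $Q$. On the group $(j,Q)$, Chebyshev's inequality and \eqref{H1} give
\[
\rho^QP^k(z)\ge c2^{-dj},\qquad\mu P^k(z)\le C2^{-dj}\zeta_Q,\qquad\zeta_Q=\sum_{Q'\in\mathcal Q_j}e^{-\operatorname{dist}(Q,Q')/2^j}\mu(Q').
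\]
So on this group the coefficients for $\mu$ are at most $C\zeta_Q$ times those for $\rho^Q$, and the latter are independent of $\zeta_Q$. Apply Lemma~\ref{mart}(ii), summing over $Q$ in $\ell^\gamma$ and over $j$ in $\ell^1$. Young's inequality gives $\sum_Q\|\zeta_Q\|_p^\gamma\le C\Theta_j(\mu)^\gamma$.
\end{proof}

\begin{lemma}\label{rough}
If $p\le2$, then $B_k\coloneqq k^{d/2}\sup_y\|\mu_k(y)\|_p\le C$ for $k\le n$.
\end{lemma}

\begin{proof}
Apply the forward expansion to the vector $(\mu_a(Q))_{a\le n,\,Q\in\mathcal Q_j}$ in $\ell^2$. For every $z$,
\[
\sum_{i\ge0}\sum_QP^i(z,Q)^2\le\sum_{i\ge0}\min(1,C2^{dj}i^{-d/2})\le C4^j .
\]
The $\ell^2$ norm of the coefficients of $W_n-1$ is bounded in $L^p$. Hence Lemma~\ref{mart}(ii) gives
\[
\Big\|\Big(\sum_{a\le n}\sum_Q\mu_a(Q)^2\Big)^{1/2}\Big\|_p\le C2^j .
\]
Also $\sum_Q\mu_a(Q)^p\le W_a^{2-p}(\sum_Q\mu_a(Q)^2)^{p-1}$. By the inequalities of Jensen, H\"older and Doob, the average of $\Theta_j(\mu_a)^p$ over $a\in[k/4,k/2]$ is therefore at most $C(4^j/k)^{p-1}$.

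Let $\epsilon<1/4$, $k\ge1/\epsilon$ and $m=\lfloor\epsilon k\rfloor$. We can choose $a\in[k/4,k/2]$ with $\sum_{4^j\le m}\Theta_j(\mu_a)\le C\epsilon^{1-1/p}$. With $f=T_{a+m,k}(\cdot,y)$, write
\[
\mu_k(y)=\mu_aP^mf+\mu_a(T_{a,a+m}-P^m)f .
\]
The first term is at most $Cm^{-d/2}W_a\,|f|_1$, which has norm at most $Cm^{-d/2}$. By Lemma~\ref{box}, the second has norm at most $C\epsilon^{1-1/p}k^{-d/2}B_{k-a}$. Thus $B_k\le C_\epsilon+C\epsilon^{1-1/p}\max_{k'<k}B_{k'}$. Taking $\epsilon$ small completes the proof.
\end{proof}

The next lemma replaces an arbitrary initial condition by flat ones. It is a pathwise inequality, so it can be inserted in any square function.

\begin{lemma}\label{dom}
Let $\kappa>0$, $1\le m\le n$ and $4^j\le4m$. There are times $t_i\in[0,m]$, depending only on $m$, such that for every finite measure $\mu$,
\[
\mu_m\le C_\kappa\sum_{i\ge0}2^{id/2}\,(\pi_i*\rho_j)\,T_{t_i,m}.
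\]
Here $\pi_i$ is an $\F_{t_i}$-measurable measure with $\|\,|\pi_i|\,\|_p\le\kappa^i|\mu|$ and $|\pi_i|\le\max_{k\le m}|\mu_k|$.
\end{lemma}

\begin{proof}
For $\ell\le n$, split $T_{0,\ell}=U+V$, where
\[
U(x,y)=\min\big(T_{0,\ell}(x,y),L'\ell^{-d/2}\big)\1_{\{|y-x-\ell v|\le L\sqrt\ell\}} .
\]
By Lemma~\ref{rough} with exponent $\gamma$, we have $\E V\1(x)\le L^{-2}+CL^d(L')^{1-\gamma}$. Since $V\1(x)\le W^x_\ell$, interpolation with \eqref{standing} lets us choose $L$ and $L'$ so that $\|V\1(x)\|_p\le\kappa$ for all $\ell\le n$.

Put $s_i=m-\lfloor2^{-i}m\rfloor$, and let $I$ be the first index with $s_I=m$. For $i<I$, split $T_{s_i,s_{i+1}}=U_i+V_i$ in this way. With $\nu_i=\mu V_0\cdots V_{i-1}$,
\[
\mu_m=\sum_{i<I}\nu_iU_iT_{s_{i+1},m}+\nu_I,\qquad\nu_i\le\mu_{s_i},\qquad\|\,|\nu_i|\,\|_p\le\kappa^i|\mu| .
\]
Since $2^{-i-2}m\le s_{i+1}-s_i\le m$, we have $\nu_iU_i\le C2^{id/2}\nu_i*\pi_i'*\rho_j$ for a deterministic probability measure $\pi'_i$. Since $2^I>m$, we also have $\nu_I\le C2^{Id/2}\nu_I*\rho_j$. Take $t_i=s_{i+1}$ and $\pi_i=\nu_i*\pi'_i$ for $i<I$, and take $t_I=m$ and $\pi_I=\nu_I$.
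\end{proof}

\begin{proof}[Proof of Proposition~\ref{transfer}]
Take $\kappa=2^{-d}$. Choosing $4^j\asymp m$ in Lemma~\ref{dom} gives
\begin{equation}\label{flat}
\delta_xT_{0,m}\le C(m+1)^{-d/2}\sum_i2^{id/2}\chi_i^x\;\1T_{t_i,m},
\end{equation}
where $\chi^x_i$ is $\F_{t_i}$-measurable and $\|\chi_i^x\|_p\le\kappa^i$. This also holds trivially for $m=0$.

\smallskip\textbf{Part (i).} By \eqref{flat}, $\|\mu_k(z)\|_p\le Ck^{-d/2}$. The same holds for an exponent in $(p,p')$. As in \cite{JL4}, we interpolate between that bound and $\E\mu_k(z)=P^k(0,z)$.

\smallskip\textbf{Part (ii).} The forward coefficients of $W_n-W_\ell$ are positive linear functions of $\mu_\ell$. Insert Lemma~\ref{dom} with $m=\ell$. The $i$-th term gives part of the coefficients of the polymer started at time $t_i$ from $\pi_i*\rho_j$. Its contribution is thus at most $C2^{id/2}\kappa^iF_{j,n}$.

\smallskip\textbf{Part (iii).} Let $\bar\nu$ be a probability measure with atoms at most $2^{-dJ}$. Let $\mu$ be a random measure, independent of the positive layers, with $\|\mu(y)\|_p\le\bar\nu(y)$ for all $y$. We claim that
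\begin{equation}\label{spread}
\|\Delta_n(\mu)\|_p\le C\Sigma_J .
\end{equation}
Put $m=4^J\wedge n$ and $f=T_{m,n}\1$, so that $\Delta_n(\mu)=\mu(T_{0,m}-P^m)f+\mu P^m(f-\1)$. In Lemma~\ref{box} we have $\Theta_j(\mu)\le2^{-d(1-1/\gamma)(J-j)}$, and the supremum is at most $2F_{j,n}$. This bounds the first term. The second vanishes if $m=n$, and otherwise has norm at most $CF_{J,n}$ by \eqref{H1} and \eqref{mono}. This proves \eqref{spread}.

Now let $b=\lfloor n/2\rfloor$, $I=(b,n)$ and $I'=(0,b]$. Then
\[
W^\nu_{0,n}-1=(1-\E_I)W^\nu_{0,n}+\E_I(1-\E_{I'})W^\nu_{0,n},
\]
and by time reversal it suffices to treat the first term. Its backward coefficient at $(k,z)$, for $k\in I$, is
\[
\sum_{x,y}\frac{\nu(x,y)}{P^n(x,y)}(\delta_xT_{0,b}P^{k-b})(z)\,Z_{k,n}(z,y)\le C\sum_i2^{id/2}(\1T_{t_i,b}P^{k-b})(z)\,(Z_{k,n}\nu_i)(z),
\]
where $\nu_i(y)=\sum_x\nu(x,y)\chi^x_i$. Here we used \eqref{H2} and \eqref{flat}. The $i$-th product on the right is the coefficient of $(1-\E_I)\1Z_{t_i,n}\nu_i$. By monotonicity,
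\begin{equation}\label{half}
\|(1-\E_I)W^\nu_{0,n}\|_p\le C\sum_i2^{id/2}\Big\|(1-\E_I)\sum_y\nu_i(y)\cev W^{n,y}_{n-t_i-1}\Big\|_p .
\end{equation}
The inner sum is the mass of the reversed polymer started from $\nu_i$. The measure $\nu_i$ is independent of the layers which that polymer visits, and $(1-\E_I)|\nu_i|=0$. By \eqref{spread}, the $i$-th norm is at most $C\kappa^i\Sigma_J$.

\smallskip\textbf{Part (iv).} Repeat the argument with $\nu=\delta_{(x,y)}$, $I=(b,n-\ell)$ and $I'=(\ell,b]$. Since $(1-\E_I)\cev W^{n,y}_\ell=0$, the $i$-th norm in \eqref{half} is at most $2\kappa^i\|W_n-W_\ell\|_p$. By part (ii), $\|(1-\E_{(\ell,n-\ell)})W^{x,y}_{0,n}\|_p\le CF_{j,n}$. Finally, \eqref{H2} gives $\E_{(\ell,n-\ell)}W^{x,y}_{0,n}=W^x_\ell\cev W^{n,y}_\ell(1+O(\ell/\sqrt n))$.
\end{proof}

\section{Flat initial conditions away from criticality}\label{s:sub}

In this section and the next, $(\beta,\lambda)$ is fixed and weak disorder holds. Thus \eqref{standing} holds for all $n$ and every $p'<q$. Our goal is the following.

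\begin{proposition}\label{flatrate}
For every $p\in[1,q)$, we have $F_j\asymp\eps_{4^j}$.
\end{proposition}

We may assume that $p>1$, since the case $p=1$ then follows from H\"older's inequality. We may also assume that $j$ is large. Let
\[
\Lambda_i=\big\{(k,z)\colon4^i\le k<4^{i+1},\ z-\lfloor kv\rfloor\in[0,2^i)^d\big\}.
\]
By \eqref{H2}, $\rho_jP^k(z)\ge c2^{-di}$ on $\Lambda_i$ for all $i\ge j$. The backward expansion and Fatou's lemma therefore give
\begin{equation}\label{low}
F_j\ge c\,\Big\|\Big(\sum_{i\ge j}4^{-di}\sum_{(k,z)\in\Lambda_i}w(k,z)^2\Big)^{1/2}\Big\|_p .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{flatrate} for $q>q_0$]
Put $n=4^j$, so that $\rho_jP^k\le C(n+k)^{-d/2}$.

\smallskip\textbf{Upper bounds.} For $\gamma=p\wedge2>q_0$, the backward expansion and Lemma~\ref{mart}(ii) give
\begin{equation}\label{easy}
F_{j,N}\le C\|W_N\|_p\Big(\sum_k|\rho_jP^k|_\gamma^\gamma\Big)^{1/\gamma}\le C\|W_N\|_p\,2^{-dj(1-q_0/\gamma)} .
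\end{equation}
This settles the case $q>2$. For $q\le2$, Lemma~\ref{mart}(iii) gives
\[
\P(|\Delta_\infty(\mu)|>t)\le C\sum_{k\ge1,\,z}\E\phi\big(\mu P^k(z)W_\infty/t\big).
\]
By Theorem~\ref{A}(i), $\E\phi(aW_\infty)$ is at most $Ca^q$ if $q<2$, and at most $Ca^2\log(2+1/a)$ if $q=2$. For $q<2$ we obtain
\begin{equation}\label{weak}
\P(|\Delta_\infty(\mu)|>t)\le Ct^{-q}\sum_{k\ge1}|\mu P^k|_q^q,
\end{equation}
which is at most $C(\eps_n/t)^q$ for $\mu=\rho_j$. For $q=2$ we obtain $\P(|\Delta_\infty(\rho_j)|>s\eps_n)\le Cs^{-2}\log(2+s)$ for $s\ge1$. In both cases, integration gives $F_j\le C\eps_n$.

\smallskip\textbf{Lower bound for $q\ge2$.} We keep only $i=j$ in \eqref{low}, and note that $|\Lambda_j|\asymp n^{1+d/2}$. For $q>2$ the claim follows from Jensen's inequality.

For any $m$, Lemma~\ref{mart}(i) allows us to replace $w(k,z)$ by $w^{(m)}(k,z)=T_{k,k+m}\1(z)$. Let $q=2$, $m=\lfloor n^{1/4}\rfloor$ and $u=n^\epsilon$, with $\epsilon$ small. By the upper bound and Proposition~\ref{transfer}(ii),
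\[
\E(W_m\wedge u)^2\ge\E(W_\infty\wedge u)^2-2u\|W_\infty-W_m\|_1\ge c\log n .
\]
So $\sum_{\Lambda_j}(w^{(m)}\wedge u)^2$ has mean at least $c|\Lambda_j|\log n$. Its variance is at most $C|\Lambda_j|m^{d+1}u^4=o(|\Lambda_j|^2)$. This gives $F_j\ge c\eps_n$.

\smallskip\textbf{Lower bound for $q_0<q<2$.} We show that high values of $w$ do not come in large clusters. Let $K=d+3$ and $u=2^{KI}$, and consider the event
\[
E=\{W_\ell\ge\ell^K\text{ for }\ell=2^{i_0},2^{i_0+1},\dots,2^I\}.
\]
Suppose that $W_\infty>2u$ and $E$ fails. Then $W_\ell<\ell^K$ and $W_\infty-W_\ell>u$ for one of these $\ell$. By \eqref{weak} and Proposition~\ref{transfer}(i), for any $s\in(q_0,q)$ this has probability at most
\[
Cu^{-q}\ell^{K(q-s)}\sum_{k>\ell}\E|\mu_k|_s^s\le Cu^{-q}\ell^{K(q-s)+1-\frac d2(s-1)} .
\]
The exponent of $\ell$ is negative for $s$ close to $q$. Fixing $i_0$ large, we get $\P(E)\asymp u^{-q}$, uniformly in $I\ge i_0$.

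Let $E'$ be the translate of $E$ by $(k,z)$, where $k\ge0$. Let $\ell$ be the largest power of two below $\frac12\max(k,|z|_1)$. If $\ell\ge2^I$, then $E$ and $E'$ are independent. If $2^{i_0}\le\ell<2^I$, we claim that
\[
\P(E\cap E')\le C\ell^{1-K}u^{-q}.
\]
Indeed, $E$ implies $W_\ell\ge\ell^K$, which has probability at most $\ell^{-K}$. If $k\ge\ell$, this event is independent of $E'$. If $k<\ell$, then $|z|_1>2\ell$, so it is independent of $W'=T_{k,\ell}\1(z)$. In that case Theorem~\ref{A} gives $\P(E'|\F_\ell)\le C(W'/u)^q$ and $\E(W')^q\le C\ell$, and the claim follows.

These bounds are summable over $(k,z)$, and only boundedly many $(k,z)$ are not covered by them. Hence the number $N$ of sites of $\Lambda_j$ at which the translate of $E$ occurs satisfies $\E N^2\le C\E N+(\E N)^2$. Choose $I$ with $u^q\asymp|\Lambda_j|$. Then $\P(N\ge1)\ge c$. With $m=2^I$ we obtain $F_j\ge cn^{-d/2}u\ge c\eps_n$.
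\end{proof}

\section{Flat initial conditions at criticality}\label{s:crit}

Throughout this section $q=q_0$. Write
\[
b_N(\mu)=\E|\mu_N|^p,\qquad A_N(p)=\E W_N^p,\qquad a_j=A_{4^j}(q).
\]
We will prove that $a_j\asymp j$ and $F_j^q\asymp1/j$.

\subsection{Growth of the critical moment}
In this subsection, constants are uniform in $p\in[1+\frac1d,2]$. With $I_k=|\mu_kP|_2^2/W_k^2$, Lemma~\ref{mart}(iv) gives
\begin{equation}\label{incr}
\sum_{k<n}\E[W_k^pI_k]\le CA_n(p).
\end{equation}

\begin{lemma}\label{gap}
Let $t=4^j$ with $j$ large, let $n=t^{3d}$, and assume that $A_n(p)\le t$. Then for all $N\ge n$,
\[
A_N(p)\le CA_n(p)\,b_{N-t}\big(P^t(0,\cdot)\big).
\]
\end{lemma}

\begin{proof}
We have $|\mu_kP|_p^p\le W_k^pI_k^{p-1}$. By H\"older's inequality and \eqref{incr}, $\sum_{k<n}\E|\mu_kP|_p^p\le CA_n(p)n^{2-p}$. So there is $k\le n-t$ with
\[
\sum_{i=k}^{k+t-1}\E|\mu_iP|_p^p\le CA_n(p)\,t\,n^{1-p}\le C/t .
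\]
With $f=T_{k+t,N}\1$, write $W_N=\mu_kP^tf+\mu_k(T_{k,k+t}-P^t)f$. By Jensen's inequality, the $p$-th moment of the first term is at most $A_n(p)b_{N-t}(P^t(0,\cdot))$. By the forward expansion, that of the second is at most $CA_N(p)/t$, which can be absorbed in the left-hand side.
\end{proof}

\begin{lemma}\label{deriv}
There is $c_1>0$ such that $A_n(p)\le2A_n(q)$ whenever $0\le p-q\le c_1/A_n(q)$.
\end{lemma}

\begin{proof}
It suffices to show that $A_n'(p)\le CA_n(p)^2$ on $[q,2]$. Let $W_k^*=\max_{i\le k}W_i$. Since $\E[W_n^p|\F_k]\le W_k^pA_n(p)$,
\[
A_n'(p)\le\E[W_n^p\log W_n^*]\le A_n(p)\sum_{k=1}^n\E\big[W_k^p\log(W^*_k/W^*_{k-1})\big].
\]
If $W_k\le2W_{k-1}^*$, the $k$-th integrand is at most $C((W_k^*)^p-(W^*_{k-1})^p)$. Otherwise it is at most $CW_{k-1}^p|W_k/W_{k-1}-1|^3$, whose conditional mean is at most $CW_{k-1}^pI_{k-1}$. By Doob's inequality and \eqref{incr}, the sum is at most $CA_n(p)$.
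\end{proof}

\begin{proposition}\label{growth}
We have $a_j\ge cj$.
\end{proposition}

\begin{proof}
Let $p=q+2\vartheta/d\le2$ with $\vartheta>0$, so that $\frac d2(p-1)=1+\vartheta$. Put $R=2^j$, $t=R^2$, $n=t^{3d}$ and $s=4^{\lfloor j/8\rfloor}\le R^{1/4}$. Applying Lemma~\ref{mart}(iv) to one layer after another gives, for a probability measure $\mu$,
\begin{equation}\label{bD}
b_N(\mu)-1\asymp\sum_{k=1}^ND_{N-k}(\mu P^k),\qquad D_N(\mu)=\sum_z\mu(z)^2\,\E\Big[(W_N^z)^2\Big(\sum_x\mu(x)W^x_N\Big)^{p-2}\Big].
\end{equation}
We compare two initial conditions by means of the single quantity
\[
V_N=\E\Big[W_N^2\Big(\sum_{|x|_\infty\le R}W_N^x\Big)^{p-2}\Big].
\]
It increases in $N$, because $(x,y)\mapsto x^2y^{p-2}$ is convex on $(0,\infty)^2$.

First let $\tilde\rho$ be the probability measure proportional to $e^{-|z|_1/R}$. For every $k$, the measure $\tilde\rho P^k$ changes by at most a factor $e^d$ over sup-distance $R$. As $p\le2$, this gives $D_N(\tilde\rho P^k)\le CV_N|\tilde\rho P^k|_p^p\le CV_N(R^2+k)^{-1-\vartheta}$. By \eqref{H1}, $P^t(0,\cdot)$ is at most a constant times a translate of $\tilde\rho$. Hence
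\begin{equation}\label{up}
b_N\big(P^t(0,\cdot)\big)\le C\big(1+V_NR^{-2\vartheta}/\vartheta\big).
\end{equation}

Next let $\mu$ be a probability measure on $[-s,s]^d$, and let $s^2\le k\le R/4$. The support of $\mu P^k$ has sup-diameter at most $R$. Moreover $\mu P^k\le Ck^{-d/2}$, and $|\mu P^k|_2^2\ge ck^{-d/2}$ by Chebyshev's inequality. Thus $D_N(\mu P^k)\ge cV_Nk^{-1-\vartheta}$. Apply this in \eqref{bD} to $\mu_s/W_s$, conditionally on $\F_s$. If $\vartheta j$ exceeds a large constant, we get
\begin{equation}\label{down}
A_{N+R}(p)\ge cA_s(p)V_N\sum_{s^2\le k\le R/4}k^{-1-\vartheta}\ge cA_s(p)V_Ns^{-2\vartheta}/\vartheta .
\end{equation}

If also $A_n(p)\le t$, then Lemma~\ref{gap}, \eqref{up} and \eqref{down} yield
\[
A_{N+R}(p)\le CA_n(p)\Big(1+(s/R)^{2\vartheta}\frac{A_{N+R}(p)}{A_s(p)}\Big).
\]
Since $p>q$, we have $A_{N+R}(p)\to\infty$ as $N\to\infty$. Therefore $A_n(p)\ge c2^{\vartheta j}A_s(p)$.

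Now fix a small $\epsilon$, and suppose that $j\ge1$ is minimal with $a_{3dj}\le\epsilon j$. Then $j\ge1/\epsilon$. Take $p=q+c_1/a_{3dj}$, so that $\vartheta j\ge c_1/\epsilon$. By Lemma~\ref{deriv}, the conditions above hold and
\[
2a_{3dj}\ge c2^{c_1/\epsilon}a_{\lfloor j/8\rfloor}.
\]
If $\epsilon$ is small enough, then $j'=\lfloor j/(24d)\rfloor\ge1$ also satisfies $a_{3dj'}\le\epsilon j'$. This contradicts minimality.
\end{proof}

\subsection{Peaks and the upper bound}
Define
\[
h(\mu)=\limsup_{p\uparrow q}\,(q-p)\,b_\infty(\mu),\qquad h_j=h(\rho_j).
\]
By Theorem~\ref{A}(i), $(q-p)A_\infty(p)\asymp1$ for $p\in[1,q)$. If $\mu\le\pi*\rho_j$, then $h(\mu)\le|\pi|^qh_j$. We claim that for large $j$,
\begin{equation}\label{ha}
h_j\le C/a_{\lfloor j/2\rfloor},\qquad a_{3dj}\ge c\min(1/h_j,4^j).
\end{equation}
For the first bound, let $s=4^{\lfloor j/2\rfloor}$. The measure $\mu_s*\rho_{j+2}$ is at least $cW_s$ times a translate of $\rho_j$. Convolution decreases $b_\infty$, so $A_\infty(p)\ge cA_s(p)b_\infty(\rho_j)$. Now let $p\uparrow q$. For the second bound, we may assume that $a_{3dj}\le4^j$. In Lemma~\ref{gap}, let $N\to\infty$ and then $p\uparrow q$.

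Next put
\[
S_N(\mu)=\Big(\sum_{k<N}|\mu_k|_2^2\Big)^{1/2},\qquad Y_N(\mu)=\sup_{k\le N}|\mu_k|_2 .
\]
The first quantity dominates the $\ell^2$ norm of the forward coefficients of $\Delta_N(\mu)$. The following lemma says that it can only be large because of a peak. The use of exponential growth of the second moment for this purpose is inspired by \cite{Y,JL1}.

\begin{lemma}\label{peak}
We have $\|S_N(\mu)\|_{q,\infty}\le C\|Y_N(\mu)\|_{q,\infty}$ and $\|Y_\infty(\mu)\|_{q,\infty}^q\le Ch(\mu)$.
\end{lemma}

\begin{proof}
Let $y_k=|\mu_k|_2^2$. Since $q<2$, Theorem~\ref{A}(ii) provides $m$ with $\E|\delta_0T_{0,m}|_2^2\ge2$. Dropping cross terms gives $\E[y_{k+m}|\F_k]\ge2y_k$. We also have $\E[y_{k+1}^2|\F_k]\le Cy_k^2$. For a bounded stopping time $\sigma$, it follows that
\[
2\E\sum_{k<\sigma}y_k\le\E\sum_{k<\sigma}y_{k+m}\le\E\sum_{k<\sigma}y_k+C\E y_\sigma .
\]
Thus $\E\sum_{k<\sigma}y_k\le C\E y_\sigma$.

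Let $N<\infty$ and $y_0\le t^2$, and take $\sigma=N\wedge\inf\{k\colon y_k>t^2\}$. For $L>1$,
\[
\E y_\sigma\le L\,\E[Y_N^2\wedge t^2]+\E\sum_{k<\sigma}y_{k+1}\1_{\{y_{k+1}>Ly_k\}}\le L\,\E[Y_N^2\wedge t^2]+\frac CL\,\E\sum_{k<\sigma}y_k .
\]
Taking $L$ large gives $\E[S_N^2\wedge t^2]\le C\E[Y_N^2\wedge t^2]$, and this is trivial if $y_0>t^2$. As $q<2$, the right-hand side is at most $Ct^{2-q}\|Y_N\|^q_{q,\infty}$. This proves the first claim.

For the second, let $\sigma=\inf\{k\colon|\mu_k|_2>t\}$. By superadditivity of $x^p$,
\[
b_\infty(\mu)\ge A_\infty(p)\,\E\big[|\mu_\sigma|_p^p;\sigma<\infty\big]\ge A_\infty(p)\,t^p\,\P(\sigma<\infty).
\]
Multiply by $q-p$ and let $p\uparrow q$.
\end{proof}

From now on $p\in(1,q)$ is fixed. Put
\[
g_j=\|Y_{4^j}(\rho_j)\|_{q,\infty}^q,\qquad G_j=\sum_{i\ge j}g_i .
\]
Lemma~\ref{peak}, \eqref{ha} and Proposition~\ref{growth} give
\begin{equation}\label{critup}
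F_j^q+g_j\le Ch_j\le C/j .
\end{equation}
This is the upper bound in Proposition~\ref{flatrate}.

\subsection{The lower bound}
We need two inequalities for $g_j$. The first says that the tail of the total mass is produced by peaks.

\begin{lemma}\label{hG}
We have $h_j\le CG_j$.
\end{lemma}

\begin{proof}
Start from $\mu=\rho_j$, and let $M_k=|\mu_k|$ and $\tau=\inf\{k\colon M_k>2\}$. For $s\in(1,q)$, we have $\E M_\infty^s\le4+A_\infty(s)\E[M_\tau^2;\tau<\infty]$. Hence
\[
h_j\le C\sup_N\E(M_{\tau\wedge N}-1)^2\le C\,\E\sum_{k<\tau}|\mu_kP|_2^2 .
\]
For $|x|\le1$ we have $\phi(x+y)-\phi(x)-\phi'(x)y\ge c\phi(y)$. By Lemma~\ref{mart}(iv), for $k<\tau$ the drift of $\phi(M_k-1)$ is therefore at least $c|\mu_kP|_2^2$. Together with Lemma~\ref{mart}(iii), this gives
\[
h_j\le C\,\E\phi(S_\tau)\le C\,\E\phi(S_{4^j})+C\sum_{i>j}\E\phi(S^{(i)}),\qquad S^{(i)}=\1_{\{\tau>4^{i-1}\}}\Big(\sum_{4^{i-1}\le k<4^i}|\mu_k|_2^2\Big)^{1/2}.
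\]
Since $1<q<2$, we have $\E\phi(X)\le C\|X\|^q_{q,\infty}$. By Lemma~\ref{peak}, the first term is at most $Cg_j$.

For $S^{(i)}$, apply Lemma~\ref{dom} with $m=4^{i-1}$ and the measure $\rho_i$. On $\{\tau>m\}$, all the $\pi_l$ have mass at most $2$. Conditioning the $l$-th term on $\F_{t_l}$ and using Lemma~\ref{peak}, we get
\[
\|S^{(i)}\|_{q,\infty}\le C\sum_l2^{ld/2}\,\E\big[|\pi_l|^q;|\pi_l|\le2\big]^{1/q}g_i^{1/q}\le C\sum_l2^{ld/2}\kappa^{l/q}g_i^{1/q}.
\]
For small $\kappa$ this is at most $Cg_i^{1/q}$.
\end{proof}

The second inequality says that a peak at scale $j$ can grow until it is visible at later scales.

\begin{lemma}\label{key}
For large $j$, we have $g_j\big(a_j-C_1\log(1/g_j)\big)\le CF_j^q$.
\end{lemma}

\begin{proof}
Let $m=4^j$, $g=g_j$ and $X=\rho_jT_{0,2m}\1$. By \eqref{critup}, $g$ and $F_j$ are small.

\smallskip\textbf{Step 1.} We show that
\begin{equation}\label{step1}
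\E[X^q;X\ge1/g]\ge cg\big(a_j-C\log(1/g)\big).
\end{equation}
Start from $\mu=\rho_j$ and choose $t$ with $t^q\P(Y_m>t)\ge g/2$. In particular $t^q\ge g/2$. Let $\sigma=\inf\{k\colon|\mu_k|_2>t\}$. By Theorem~\ref{A}(i),
\[
\P\Big(\sup_k|\mu_k|>\frac{t^2}{2g^2}\Big)\le Cg^{2q}t^{-2q}\le\frac g4\,t^{-q}.
\]
So with probability at least $gt^{-q}/4$, we have $\sigma\le m$ and $|\mu_\sigma|\le t^2/(2g^2)$. On this event, the atoms of $\mu_\sigma$ below $g^2$ contribute at most $t^2/2$ to $|\mu_\sigma|_2^2$. The $q$-th powers of the remaining atoms therefore sum to at least $ct^q$.

The function $x\mapsto(x-1/g)_+^q$ is convex and superadditive on $[0,\infty)$, and at least $m$ layers remain after $\sigma$. Conditioning on $\F_\sigma$ thus gives
\[
\E(X-1/g)_+^q\ge cg\,\E(W_m-g^{-3})_+^q\ge cg\big(a_j-\E[W_m^q;W_m\le2g^{-3}]\big).
\]
By Theorem~\ref{A}(i), the last expectation is at most $C\log(1/g)$. This proves \eqref{step1}.

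\smallskip\textbf{Step 2.} We show that for large $u$,
\begin{equation}\label{step2}
\E[X^q;X\ge u]\le CF_j^q+Ce^{-cu^{2/d}} .
\end{equation}
For $l\ge1$ let $R=2^{j+l}$. A \emph{cell of type $l$} is a translate of
\[
\mathcal C=\big\{(k,z)\colon1\le k\le2m,\ z-\lfloor kv\rfloor\in[-R,2R)^d\big\}.
\]
Let $\G_{\mathcal C}$ be generated by the environment in $\mathcal C$, and put $S_{\mathcal C}=R^{-d}\,|(\E[w(k,z)|\G_{\mathcal C}])_{(k,z)\in\mathcal C}|_2$.

Consider $\Delta=\Delta_{2m}(\rho_{j+l})$ and $\Delta'=\E[\Delta|\G_{\mathcal C}]$. Since $\Delta+1$ is an average of $2^{dl}$ translates of $X$, superadditivity gives $\E(\Delta-1)_+\ge\E(X-2^{dl+1})_+$. Next, $\E|\Delta-\Delta'|$ is at most twice the probability that the walk started from $\rho_{j+l}$ leaves $\mathcal C$, hence at most $Ce^{-c4^l}$. Finally, the backward coefficients of $\Delta'$ have $\ell^2$ norm at most $S_{\mathcal C}$. By Lemma~\ref{mart}(iii),
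\[
\E\phi(S_{\mathcal C})\ge c\,\E(X-2^{dl+1})_+-Ce^{-c4^l}.
\]

Let $r\ge3$ be an integer, and let $l_0$ be maximal with $2^{dl_0+2}\le u$. For each $l\ge l_0$, place at least $c4^l2^{(d+2)r}$ disjoint cells of type $l$ in $\Lambda_{j+l+r}$. All these cells are disjoint, so the variables $S_{\mathcal C}$ are independent. By \eqref{low} and Lemma~\ref{mart}(i),
\begin{equation}\label{cells}
F_j\ge c2^{-dr}\,\E\Big(\sum_{\mathcal C}S_{\mathcal C}^2\Big)^{1/2}.
\end{equation}
Since $4^l=(2^{dl})^{q-1}$, we have $\sum_{l\ge l_0}4^l(x-2^{dl+1})_+\ge cx^q$ for $x\ge u$. Therefore
\[
\sum_{\mathcal C}\E\phi(S_{\mathcal C})\ge2^{(d+2)r}H,\qquad\text{where }H=c\,\E[X^q;X\ge u]-Ce^{-cu^{2/d}} .
\]
If $H\le0$, then \eqref{step2} holds. Otherwise, take $r\ge3$ minimal with $2^{(d+2)r}H\ge1$.

The expectation in \eqref{cells} is then at least a constant. Indeed, if $\sum\E[S_{\mathcal C}^2\wedge1]\ge\frac12$, then $\E e^{-\sum S_{\mathcal C}^2}\le1-c$ by independence. If not, then $\sum\P(S_{\mathcal C}>1)<\frac12$ and $\sum\E[S_{\mathcal C};S_{\mathcal C}>1]\ge\frac12$. Restricting to the event that exactly one $S_{\mathcal C}$ exceeds $1$ shows that the expectation is at least $\frac14$.

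As $dq=d+2$, we obtain $F_j^q\ge c\min(1,H)$. Since $F_j$ is small, \eqref{step2} follows. The lemma follows from \eqref{step1} and \eqref{step2} with $u=1/g$.
\end{proof}

\begin{proposition}\label{critical}
We have $a_j\asymp j$ and $F_j^q\asymp1/j$.
\end{proposition}

\begin{proof}
By Lemma~\ref{key}, for large $i$,
\begin{equation}\label{alt}
g_ia_i\le CF_i^q\quad\text{unless}\quad a_i\le2C_1\log(1/g_i).
\end{equation}
With Proposition~\ref{growth} and \eqref{critup}, this gives $g_i\le C/i^2$, and so $G_j\le C/j$. The main step is the converse bound $G_j\ge c/j$.

By \eqref{critup} and Lemma~\ref{hG}, $F_i^q\le CG_i$. So \eqref{alt} also gives $g_i\le CG_i/i+e^{-ci}$. Iterating, for every integer $K\ge1$ there is $c_K\in(0,1)$ such that for large $j$,
\begin{equation}\label{G1}
G_{Kj}\ge c_KG_j-Ce^{-cj}.
\end{equation}
Fix $K\ge12d$ with $Kc_{3d}\ge4$. We claim that there is $\epsilon>0$ such that for large $j$,
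\begin{equation}\label{G2}
jG_j\le\epsilon\quad\Longrightarrow\quad G_{Kj}\ge\tfrac12G_{3dj}.
\end{equation}
Indeed, let $3dj\le i\le Kj$. By \eqref{ha} and Lemma~\ref{hG}, $a_i\ge cj/\epsilon$. On the other hand, $g_i\ge|\rho_i|_2^q$, so $\log(1/g_i)\le CKj$. For small $\epsilon$, the exception in \eqref{alt} cannot occur, and hence $g_i\le C\epsilon G_i/j$. Summing over $i$ proves \eqref{G2}.

If $jG_j\le\epsilon$ held for all large $j$, then \eqref{G2} would give $G_{4i}\ge G_i/2$ for all large multiples $i$ of $3d$. This is incompatible with $0<G_i\le C/i$. So $f(j)\coloneqq jG_j$ exceeds $\epsilon$ for arbitrarily large $j$. By \eqref{G1} and \eqref{G2}, as $j\to\infty$,
\[
f(Kj)\ge\begin{cases}2f(j)-o(1)&\text{if }f(j)\le\epsilon,\\ c_K\epsilon-o(1)&\text{if }f(j)>\epsilon.\end{cases}
\]
Starting from a large $j_0$ with $f(j_0)>\epsilon$, induction gives $f(K^lj_0)\ge c_K\epsilon/2$ for all $l$. As $G$ is decreasing, $G_j\ge c/j$.

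Together with $g_i\le C/i^2$, this yields a constant $L$ such that, for every large $j$, some $i\in[j,Lj]$ has $g_i\ge c/i^2$. For this $i$ the exception in \eqref{alt} does not occur, so $g_ia_i\le CF_i^q\le C/i$. Hence $a_j\le a_i\le Cj$ and $F_j^q\ge F_i^q\ge cg_ia_i\ge c/j$. The opposite bounds are Proposition~\ref{growth} and \eqref{critup}.
\end{proof}

This completes the proof of Proposition~\ref{flatrate}.

\section{Proofs of the main results}

In all upper bounds below, we may increase $p$ within $(1,q)$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $J$ be maximal with $r\le2^{-dJ}$. Up to logarithmic factors, $\eps_{4^j}$ equals $2^{-dj(1-q_0/(q\wedge2))}$. For $p$ close to $q$, we have $1-1/\gamma>1-q_0/(q\wedge2)$. Hence Proposition~\ref{flatrate} gives $\Sigma_J\le C\Psi(r)$, and the upper bound follows from Proposition~\ref{transfer}(iii).

For the lower bound, let $j=J+1$ and
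\[
\nu_n(x,y)=2\rho_j(x)\rho_j(y-\lfloor nv\rfloor)\1_{\{P^n(x,y)>0\}}.
\]
For large $n$, we have $\nu_n\in\EE_n(v,M)$, and the marginals of $\nu_n$ are $\rho_j$ and a translate of it. By \eqref{H2}, $\E[W^{\nu_n}_{0,n}|\F_k]-1\to\Delta_k(\rho_j)$ for each $k$. Therefore $\liminf_n\|W^{\nu_n}_{0,n}-1\|_p\ge\sup_kF_{j,k}$. This is at least $c\Psi(r)$ for $p<q$, and it is infinite for $p\ge q$ by Theorem~\ref{A}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}]
The upper bound follows from Propositions~\ref{transfer}(ii) and~\ref{flatrate}. For the lower bound we may assume $p>1$, again by H\"older's inequality. Let $4^{j-1}<n\le4^j$. By Chebyshev's inequality, $P^n(0,\cdot)*\rho_{j+4}$ is at least a constant times a translate of $\rho_j$. Integrating out the first $n$ layers, and then using convexity and monotonicity, we get
\[
\|W_\infty-W_n\|_p\ge\|\Delta_\infty(P^n(0,\cdot))\|_p\ge\|\Delta_\infty(P^n(0,\cdot)*\rho_{j+4})\|_p\ge cF_j .
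\]
The claim on the critical moment is Proposition~\ref{critical}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{llt}]
For large $L$, the upper bound follows from Propositions~\ref{transfer}(iv) and~\ref{flatrate}. For the lower bound, let $s=\ell^{L'}$ with $L'$ an integer, and condition on $\F_s$. By \eqref{H2} and Theorem~\ref{plane}, the norm in question is at least
\[
\|W_s-W_\ell\|_p-Cs/\sqrt n\ge c\eps_\ell-C\eps_s-Cs/\sqrt n .
\]
Choose first $L'$ and then $L$ so large that the last two terms sum to at most $c\eps_\ell/2$ for all $\ell\ge2$.
\end{proof}

For Theorem~\ref{range} we need to control small drifts, which we indicate by a superscript. We view the biased walk as a simple random walk with rare exceptional steps. The proof combines a convex comparison, as in \cite{J3}, with an expansion similar to the one Lacoin \cite{L} uses for small changes of $\beta$.

\begin{lemma}\label{drift}
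Assume weak disorder at $(\beta,0)$, and let $1<p<p^*(\beta,0)$ and $\gamma=p\wedge2$. Put
\[
\Gamma=|\lambda|^{1/p}\Big(\sum_{k=1}^nk^{-\frac d2(\gamma-1)}\Big)^{1/\gamma}.
\]
There are $c,C>0$ such that, if $\Gamma\le c$, then $\|W_n^\lambda\|_p\le C$ and $F^\lambda_{j,n}\le F^0_j+C\Gamma$ for all $j$.
\end{lemma}

\begin{proof}
Write $P_\lambda=(1-\epsilon)P_0+\epsilon P'$, where $\epsilon=C|\lambda|\le\frac12$ and $P'$ is a nearest-neighbor kernel. Let $\mathcal T$ contain each time independently with probability $\epsilon$. Norms below include this extra randomness. Define $T'$ like $T$, using $P'$ at times in $\mathcal T$ and $P_0$ at other times. Then $T^\lambda$ is the average of $T'$ over $\mathcal T$. Let $\bar T$ be obtained from $T'$ by replacing the layers in $\mathcal T$ by $1$.

Given $\mathcal T$, condition on the exceptional steps. This exhibits $\bar T_{0,k}$ as a mixture of shifted copies of the unbiased matrix with $k-|\mathcal T\cap[1,k]|$ layers. Hence
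\[
\|\bar T_{0,n}\1(0)\|_p\le\|W_\infty\|_p,\qquad\|\rho_j\bar T_{0,n}\1-1\|_p\le F_j^0,
\]
where $W_\infty$ refers to $\lambda=0$. By Proposition~\ref{transfer}(i) and a binomial tail bound, we also have $\|\bar T_{0,k}(0,z)\|_{p'}\le Ck^{-d/2}$ for some $p'>p$. Since $\E\bar T_{0,k}=P_\lambda^k$, interpolation with \eqref{H1} gives $\sum_z\|\bar T_{0,k}(0,z)\|_p^\gamma\le Ck^{-\frac d2(\gamma-1)}$.

For a probability measure $\mu$, telescoping gives
\[
\mu T'_{0,n}\1-\mu\bar T_{0,n}\1=\sum_{k\le n,\,z}\1_{\{k\in\mathcal T\}}\,(\mu\bar T_{0,k-1}P')(z)\,\xi_{k,z}\,(T'_{k,n}\1)(z).
\]
Given $\mathcal T$ and the layers outside $\mathcal T$, this is a backward martingale transform. The three factors of each coefficient are independent. By Lemma~\ref{mart}(ii) and Young's inequality, the sum has norm at most $C\Gamma U$, where $U=\|T'_{0,n}\1(0)\|_p<\infty$. Taking $\mu=\delta_0$ gives $U\le2\|W_\infty\|_p$ for small $\Gamma$. Taking $\mu=\rho_j$ then gives the second claim.
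\end{proof}

\begin{proof}[Proof of Theorem~\ref{range}]
For small $v$ there is $\lambda$ with $v(\lambda)=v$ and $|\lambda|\le C|v|$. Since $W^\nu_{0,n}$ does not depend on the drift, we can apply Proposition~\ref{transfer} with this $\lambda$. Fix $p'\in(p,q)$.

\smallskip\textbf{Part (i).} The series defining $\Gamma$ converges. So Lemma~\ref{drift}, with exponent $p'$, gives \eqref{standing} for all $n$ and all $|v|\le\alpha$, if $\alpha$ is small. The bound \eqref{easy} is uniform for bounded $\lambda$. Inserting it in Proposition~\ref{transfer}(iii) proves the claim.

\smallskip\textbf{Part (ii).} Take $p$ so close to $q_0$ that $1-\frac d2(p-1)<\theta/2$. Then $\Gamma\le Cn^{-c}$ for both exponents $p$ and $p'$. For large $n$, Lemma~\ref{drift} gives \eqref{standing} and $F^\lambda_{j,n}\le F_j^0+Cn^{-c}$. Hence $\|W^\nu_{0,n}-1\|_p\le C\Psi(r(\nu))+Cn^{-c}$. Every $\nu\in\EE_n(v,M)$ has $r(\nu)\ge cn^{-d/2}$, so the second term is absorbed. For the same reason, the claim is trivial for bounded $n$.

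\smallskip\textbf{Part (iii).} Let $v(\lambda_n)=x_n/n$, and take $p$ close to $q$. In both cases $\Gamma\to0$. For fixed $\ell=4^j$, the partition functions of length $\ell$ with drift $\lambda_n$ differ from the unbiased ones by $o(1)$ in $L^p$. So Proposition~\ref{transfer}(iv) and Lemma~\ref{drift} give
\[
\limsup_{n\to\infty}\big\|W^{0,x_n}_{0,n}-W_\ell\cev W^{n,x_n}_\ell\big\|_p\le CF^0_j .
\]
For large $n$, independence gives $\|W_{\ell_n}\cev W^{n,x_n}_{m_n}-W_\ell\cev W^{n,x_n}_\ell\|_p\le C\|W_\infty-W_\ell\|_p$. Letting $j\to\infty$ completes the proof.
\end{proof}

\end{document}
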